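\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{Theo}{Theorem}[section]
\newtheorem{lem}[Theo]{Lemma}
\newtheorem{prop}[Theo]{Proposition}
\newtheorem{Coro}[Theo]{Corollary}
\newtheorem{defi}[Theo]{Definition}
\newtheorem{rema}[Theo]{Remark}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\varepsilon}
\newcommand{\cM}{\mathcal M}
\newcommand{\cI}{\mathcal I}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\rot}{curl}
\DeclareMathOperator{\tr}{tr}

\title{On the failure of Yudovich's theorem for the ideal MHD equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Yudovich's theorem does not extend to the ideal MHD equations in the plane. We exhibit compactly supported data, with continuous and arbitrarily small vorticity and current density, which generate a continuum of energy-conserving weak solutions. These solutions separate immediately, and no force is used. The same data admit no solution with bounded vorticity and current on any time interval, and this non-existence is generic in the Yudovich class. The initial vorticity and current can be given the modulus of continuity $|\log r|^{-s}$ for any $s<1$, whereas the problem is locally well-posed for $s>1$.
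\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper deals with the planar motion of an incompressible, inviscid and perfectly conducting fluid. The velocity $v$ and the magnetic field $b$ obey
\begin{equation}\label{MHD}
\left\{\begin{array}{l}
\partial_tv+v\cdot\nabla v+\nabla p=b\cdot\nabla b,\qquad x\in\RR^2,\ t>0,\\
\partial_tb+v\cdot\nabla b=b\cdot\nabla v,\\
\Div v=\Div b=0,\qquad (v,b)_{|t=0}=(v_0,b_0).
\end{array}\right.
\end{equation}
We write $\omega=\rot v$ for the vorticity, $j=\rot b$ for the current density, and
$$E(t)=\|v(t)\|_{L^2}^2+\|b(t)\|_{L^2}^2,\qquad E_0=E(0).$$

For $b_0=0$ the system reduces to the Euler equations, and Yudovich \cite{Y} proved that every $\omega_0\in L^1\cap L^\infty$ generates a unique global solution. With a magnetic field, local well-posedness is classical in $H^m$, $m>2$, see \cite{Sch,Sec}, and it extends to the Besov space $B^1_{\infty,1}$, see \cite{MY,CF}. In \cite{H}, Hmidi raised the problem of existence and uniqueness, even for a short time, when $\omega_0$ and $j_0$ are only bounded and integrable. The obstruction is a term in the equation of $j$ which is quadratic in the Riesz transforms of $\omega$ and $j$. He solved the problem for smooth vortex patches whose boundary is a non-degenerate magnetic line.

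Several negative results are known for neighboring questions. Elgindi and Masmoudi \cite{EM} showed that Riesz transforms produce a mild ill-posedness in $L^\infty$, and Wu and Zhao \cite{WZ} obtained such a result for resistive MHD. Norm inflation for MHD in supercritical spaces is studied in \cite{WYY}. Non-uniqueness under an energy inequality was discovered for the Euler equations by De Lellis and Sz\'ekelyhidi \cite{DS}. It holds for vortex sheets \cite{Sz} and for large classes of rough data \cite{CZZ}, which in the plane necessarily lie outside the Yudovich class. For ideal MHD in three dimensions, non-conservative solutions are built in \cite{BBV,FLS,EPP,GS1,GS2}. Planar viscous and resistive solutions are non-unique in $L^2_tL^p_x$, see \cite{MNY}. Planar ideal solutions of bounded energy are more rigid: Faraco and Lindberg \cite{FL} proved that they conserve the mean-square magnetic potential, and asked whether the Cauchy data determine $b$.

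We shall give a negative answer to both halves of the problem of \cite{H}. By a \emph{weak solution} on $[0,T)$ we mean a pair of divergence-free fields in $C([0,T);L^2)$ solving \eqref{MHD} in the sense of distributions. It is a \emph{Yudovich solution} if moreover $\omega,j\in L^\infty((0,T);L^2\cap L^\infty)$. For data of finite energy this covers the solutions with $\omega,j\in L^\infty_t(L^1\cap L^\infty)$ considered in \cite{H}, because their time derivative is bounded in $L^2$. We measure continuity with the norm
$$\|f\|_{C^s_{\log}}=\|f\|_{L^\infty}+\sup_{0<|x-y|\le1/2}|f(x)-f(y)|\,\big|\log|x-y|\big|^s.$$

\begin{Theo}\label{main}
Let $0<s<1$ and $\EE_0>0$. There exist divergence-free fields $v_0,b_0$, supported in $\{|x|\le\EE_0\}$ and smooth outside the origin, with
$$\|\omega_0\|_{C^s_{\log}}+\|j_0\|_{C^s_{\log}}\le\EE_0,$$
which have the following two properties.

{\bf I)} They generate a continuum of weak solutions on $[0,1)$ such that $E(t)=E_0$ for every $t$. Any two of them have different magnetic fields at arbitrarily small times. More generally, there is a continuous and strictly increasing function $d$, with $d(0)=0$, such that the same holds with $E(t)=e(t)$, for any continuous $e$ satisfying $E_0-d\le e\le E_0$.

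{\bf II)} They generate no Yudovich solution on $[0,T)$, however small $T>0$ is.
\end{Theo}

The non-uniqueness is caused by the magnetic field and not by the size of the class of solutions. Indeed, uniqueness holds in this class as soon as a Yudovich solution exists.

\begin{prop}\label{WS}
A Yudovich solution on $[0,T)$ coincides with every weak solution on $[0,T)$ which has the same data and satisfies $E(t)\le E_0$.
\end{prop}

Part II also shows that solvability in the Yudovich class is exceptional.

\begin{Coro}\label{generic}
Let $\mathcal Y$ be the Banach space of divergence-free pairs $(v_0,b_0)\in L^2$ with $\omega_0,j_0\in L^1\cap L^\infty$. The data which generate a Yudovich solution on some time interval form a meagre subset of $\mathcal Y$.
\end{Coro}

Let us comment on these statements.

\begin{rema}
The threshold $s=1$ is sharp. For $s>1$, compactly supported data with $\omega_0,j_0\in C^s_{\log}$ belong to $B^1_{\infty,1}\cap L^2$. They have a local Lipschitz solution \cite{MY,CF}, to which Proposition \ref{WS} applies. We do not treat the endpoint $s=1$.
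\end{rema}

\begin{rema}
With $e=E_0-d$ we obtain solutions whose energy decreases strictly from the initial time. With $e=E_0$ we see that, in the plane, the question of \cite{FL} has a negative answer even under energy conservation.
\end{rema}

\begin{rema}
The solutions of Part I are only shown to be continuous in $L^2$. We do not know whether two of them can have $\omega$ and $j$ in some $L^p$.
\end{rema}

{\bf Outline of the proof.} Every divergence-free field gives a stationary solution with $v=b$. We choose infinitely many such states, accumulating at the origin. Each has a small vorticity but a large strain near a null point of $b$, as in the example of Bahouri and Chemin \cite{BC}. On the $k$-th state we place a weak Alfv\'en wave. Combining a large deformation with a fast oscillation is an idea of Bourgain and Li \cite{BL}. The difference with the Euler equations is that a compressed Alfv\'en wave keeps its velocity amplitude, so that its vorticity becomes very large at a time $T_k\to0$.

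A wave of vorticity $\Omega$ can be damped at a rate much smaller than $\Omega$ by a Reynolds stress which costs much less energy than it releases. Hence a tiny reserve of energy suffices to start the damping, after which the reserve grows exponentially. The wave $k+1$ provides the reserve for the wave $k$, and this chain has no first element. It produces a subsolution whose energy is below $E_0$ for all $t>0$, and convex integration turns it into exact solutions. A different transfer from infinitely small scales underlies the non-uniqueness result of \cite{CP}.

The main difficulty is that the reserve vanishes at $t=0$, so that each wave must be followed exactly until it is damped. The usual stability estimates lose a factor $\exp(C\int\Omega\,dt)$, which exceeds all that can be gained. We overcome this by using that only one of the two Els\"asser variables has a very large gradient.

Section \ref{tools} gathers the basic tools and Section \ref{stab} contains the stability estimate. In Section \ref{waves} we define the data and build smooth solutions, which are joined into a subsolution in Section \ref{damp}. The results above are proved in Section \ref{proofs}. The convex integration argument is postponed to Section \ref{convex}.

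\section{Basic tools}\label{tools}

We use the following notation.
\begin{itemize}
\item $\|\cdot\|_p$ is the norm of $L^p(\RR^2)$ and $B_r$ is the disc of radius $r$ centered at $0$. Estimates on time-dependent fields hold at each time.
\item $\xi^\perp=(-\xi_2,\xi_1)$, $\nabla^\perp=(-\partial_2,\partial_1)$ and $(\Div M)_i=\sum_l\partial_lM_{il}$.
\item $f\simeq g$ means that $f-g$ is a gradient, that is $\rot(f-g)=0$.
\item For divergence-free fields, $[X,Y]=X\cdot\nabla Y-Y\cdot\nabla X=\Div(Y\otimes X-X\otimes Y)$. One has
\begin{equation}\label{bracket}
[X,\nabla^\perp H]=\nabla^\perp(X\cdot\nabla H).
\end{equation}
\end{itemize}

\subsection{Els\"asser variables}
Set $Z=v+b$, $z=v-b$ and $V=(Z,z)$, so that the energy is $E(V)=\frac12\|V\|_2^2$. With $D_Z=\partial_t+Z\cdot\nabla$ and $D_z=\partial_t+z\cdot\nabla$, the system \eqref{MHD} reads
\begin{equation}\label{Els}
D_zZ+\nabla p=0,\qquad D_Zz+\nabla p=0.
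\end{equation}
It is also equivalent to $\cM(V)\simeq0$ and $\cI(V)=0$, where
$$\cM(V)=\partial_tZ+\Div(Z\otimes z),\qquad \cI(V)=\partial_tb+[Z,b]=\tfrac12\big(\partial_t(Z-z)-[Z,z]\big).$$
A solution is called smooth if it is continuous in time with values in every $H^m$. By the classical local theory, divergence-free data in $H^\infty$ generate a unique smooth solution, which conserves energy and persists as long as its $H^{10}$ norm is bounded. For such a solution $D_zZ=D_Zz$, and therefore $D_Z$ and $D_z$ commute.

\subsection{Symmetries}
A vector field $u$ or a matrix field $R$ is \emph{equivariant} if $u(\gamma x)=\gamma u(x)$, respectively $R(\gamma x)=\gamma R(x)\gamma^T$, for the reflections $\gamma$ in the two coordinate axes. It is \emph{fully equivariant} if this also holds for the rotation $J$ of angle $\pi/2$. Smooth solutions inherit these properties from their data.

\begin{lem}\label{flat}
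Let $V$ be a fully equivariant smooth solution whose data vanish near the origin. Then $V(t,0)=0$ and $\nabla V(t,0)=0$ for all $t$.
\end{lem}

\begin{proof}
The first claim follows from the symmetry. The matrices $\nabla Z(t,0)$ and $\nabla z(t,0)$ are trace-free and commute with $J$, so they are multiples of $J$. Their product is then symmetric. Differentiating \eqref{Els} at $x=0$ and taking the antisymmetric part, we find that they are constant in time.
\end{proof}

\begin{lem}\label{antidiv}
Let $f\in H^{-1}(\RR^2)$ be an equivariant vector field with $\rot f$ supported in $\overline B_r$. There is an equivariant field of symmetric matrices $\mathcal R_rf$, depending linearly on $f$, such that
$$\Div\mathcal R_rf\simeq f,\qquad\|\mathcal R_rf\|_1\le C_r\|f\|_{H^{-1}}.$$
\end{lem}

\begin{proof}
Let $\varphi=\nabla^\perp\psi$ with $\psi\in C^\infty_c(\RR^2)$, and let $\nabla^s\varphi$ be its symmetric gradient. Fix $\chi_r\in C_c^\infty(B_{2r})$ equal to $1$ near $\overline B_r$. As $\rot f$ is odd in each variable, it annihilates every $q$ in the span of $1,x_1,x_2,|x|^2$. Hence $\langle f,\varphi\rangle=\langle f,\nabla^\perp(\chi_r(\psi-q))\rangle$. The fields $\nabla^\perp q$ are the rigid motions, so the inequalities of Korn and Poincar\'e give
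$$|\langle f,\varphi\rangle|\le C_r\|f\|_{H^{-1}}\|\nabla^s\varphi\|_{L^2(B_{2r})}.$$
There is thus a unique $M$ in the closure of $\{\nabla^s\varphi\}$ in $L^2(B_{2r})$ such that $\langle f,\varphi\rangle=-\int_{B_{2r}}M:\nabla^s\varphi$ for all $\varphi$. It is equivariant by uniqueness, and we extend it by zero.
\end{proof}

\subsection{Subsolutions}
Let $I=(0,1)$.

\begin{defi}
A \emph{frozen pair} is an equivariant pair of divergence-free fields $V=(Z,z)\in C(I;L^2)$ such that $Z\in C^\infty(I\times\RR^2)$ and $\cI(V)=0$. A \emph{subsolution} $(V,R)$ consists of a frozen pair and an equivariant field of symmetric matrices $R\in C(I;L^1)$ such that $\cM(V)+\Div R\simeq0$.
\end{defi}

The following criterion, in the spirit of \cite{DS}, is proved in Section \ref{convex}.

\begin{prop}\label{CI}
Let $e$ and $\EE$ be positive continuous functions on $I$, with $e$ bounded. Let $(V,R)$ be a subsolution such that
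\begin{equation}\label{strict}
E(V)+4\|R\|_1<e\quad\hbox{on }I.
\end{equation}
Then there is a divergence-free $V^*\in C(I;L^2)$ with $\cM(V^*)\simeq0$, $\cI(V^*)=0$ and
$$E(V^*)=e,\qquad\|V^*-V\|_{H^{-1}}+\|b^*-b\|_2\le\EE\quad\hbox{on }I.$$
\end{prop}

\section{Stability of unbalanced solutions}\label{stab}

In this section $1\le L\le\Omega$, $0<T\le1$ and $\kappa=(L/\Omega)^{1/2}$. We assume that $\kappa$ is smaller than a suitable absolute constant, and $C$ denotes absolute constants. We say that $V=(Z,z)$ is \emph{$(L,\Omega)$-unbalanced with corrector $G$} if $G$ is a smooth, compactly supported matrix field and
\begin{equation}\label{unb}
|\nabla Z|\le L,\qquad|\nabla z|\le\Omega,\qquad|G|\le\kappa^2,\qquad|D_zG-\nabla z|\le L.
\end{equation}
The last two conditions say that the large part of $\nabla z$ oscillates quickly along the flow of $z$. We exploit this through a modified energy, in the manner of \cite{HITW}.

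\begin{lem}\label{tame}
If a smooth solution satisfies \eqref{unb} on $[0,T]$, then for $2\le m\le30$,
$$\|V(t)\|_{H^m}\le C\kappa^{-1}\exp\big(Ct\Omega\kappa^{1/29}\big)\|V(0)\|_{H^m}.$$
\end{lem}

\begin{proof}
Set $X=\|\nabla^mZ\|_2$, $Y=\|\nabla^mz\|_2$ and $\cE=X^2+\kappa^2Y^2$. For $1\le l\le m$ and $\mu=\frac{l-1}{m-1}$, the Gagliardo--Nirenberg inequalities give
\begin{equation}\label{GN}
\big\||\nabla^lz|\,|\nabla^{m+1-l}Z|\big\|_2\le C(\Omega X)^{1-\mu}(LY)^\mu\le C\Omega\kappa^\mu\cE^{1/2}.
\end{equation}
These products control the commutators of $\nabla^m$ with the transport terms of \eqref{Els}. They also control $\nabla^{m+1}p$, since $-\Delta p=\tr(\nabla z\nabla Z)$. Thus
\begin{equation}\label{rough}
\|D_z\nabla^mZ\|_2+\|D_Z\nabla^mz\|_2\le C\Omega\cE^{1/2},
\end{equation}
and in particular $\frac d{dt}\kappa^2Y^2\le C\Omega\kappa\,\cE$. In the energy identity for $\nabla^mZ$ the pressure disappears. Using \eqref{GN} for $l\ge2$ and keeping the terms with $l=1$, we get
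$$\frac d{dt}X^2\le-\int\mathcal B(\nabla z;\nabla^mZ)\,dx+C\Omega\kappa^{1/29}\cE,$$
where $\mathcal B$ has constant coefficients, is linear in its first argument and quadratic in the second. On the other hand, by \eqref{unb} and \eqref{rough},
$$\frac d{dt}\int\mathcal B(G;\nabla^mZ)\,dx\le\int\mathcal B(\nabla z;\nabla^mZ)\,dx+C(L+\kappa^2\Omega)\cE.$$
The sum $\widetilde\cE=\cE+\int\mathcal B(G;\nabla^mZ)\,dx$ is comparable to $\cE$ because $\kappa$ is small. Since $L=\kappa^2\Omega$, it satisfies $\frac d{dt}\widetilde\cE\le C\Omega\kappa^{1/29}\widetilde\cE$. We conclude by Gronwall's lemma and the conservation of energy.
\end{proof}

\begin{prop}\label{stability}
There is an absolute constant $C$ such that the following holds with $\Theta=C\kappa^{-1}\exp(CT\Omega\kappa^{1/29})$. Let $V_a=(Z_a,z_a)\in C^1([0,T];H^\infty)$ be divergence-free and $(L,\Omega)$-unbalanced with corrector $G$, and assume
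$$\partial_tZ_a+z_a\cdot\nabla Z_a\simeq F^+,\qquad\partial_tz_a+Z_a\cdot\nabla z_a\simeq F^-.$$
Let $V^0\in H^\infty$ be divergence-free and let
$$\EE\ge\|V^0-V_a(0)\|_2+\sup_t\|(F^+,F^-)\|_2,\qquad M\ge\|V^0\|_{H^{10}}+\sup_t\|V_a\|_{H^{10}}.$$
If $\Theta\EE^{4/5}M^{1/5}(1+\sup|\nabla G|)<1$, then the solution $V$ with data $V^0$ is smooth on $[0,T]$, and
\begin{gather*}
\|V\|_{H^{30}}\le\Theta\|V^0\|_{H^{30}},\qquad\|V-V_a\|_2\le\Theta\EE,\\
\|V-V_a\|_{H^1\cap L^\infty}\le\Theta\EE^{9/10}M^{1/10},\qquad\|V-V_a\|_{W^{1,\infty}}\le\Theta\EE^{4/5}M^{1/5}.
\end{gather*}
\end{prop}

\begin{proof}
The energy estimates for the two differences are
$$\frac d{dt}\|Z-Z_a\|_2\le L\|z-z_a\|_2+\|F^+\|_2,\qquad\frac d{dt}\|z-z_a\|_2\le\Omega\|Z-Z_a\|_2+\|F^-\|_2.$$
Hence $\|Z-Z_a\|_2+\kappa\|z-z_a\|_2$ obeys a Gronwall inequality with rate $\kappa\Omega$, which gives the $L^2$ bound. As long as $\|V-V_a\|_{W^{1,\infty}}(1+\sup|\nabla G|)\le1$, the solution is $(2L,2\Omega)$-unbalanced with corrector $G$, and Lemma \ref{tame} bounds it in $H^{10}$ and $H^{30}$. The last two estimates then follow by interpolation between $L^2$ and $H^{10}$. They show that the above condition holds strictly, at $t=0$ as well, so it persists up to time $T$.
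\end{proof}

\section{Alfv\'en waves near a null point}\label{waves}

\subsection{The initial data}
Fix $s\in(0,1)$ and set $\sigma=(1-s)/3$. We choose first a large constant $K$, with $K^{2\sigma}\ge10$, and then a large $N_1$. For $k\ge1$ define
\begin{gather*}
N_{k+1}=K^2N_k,\qquad\rho_k=e^{-N_k},\qquad r_k=\rho_k\exp(-N_k^{1-\sigma}),\qquad\lambda_k=\rho_k^{-K},\\
L_k=N_k^\sigma,\qquad\Omega_k=L_kN_k\log N_k,\qquad T_k=L_k^{-1}\log(N_k\Omega_k),
\end{gather*}
and let $T_0=1$. Then $\rho_{k+1}=\lambda_k^{-K}$, $L_{k+1}\ge10L_k$, $T_1<1$ and
\begin{equation}\label{times}
2\log N_k\le L_kT_k\le3\log N_k,\qquad L_kT_{k+1}\le\tfrac12\log N_k.
\end{equation}
In particular $T_k\to0$ and $T_{k+1}<T_k-2/L_k$.

From now on, $C$ denotes constants independent of $k$, $K$ and $N_1$, while $C_K$ may depend on $K$. We drop the index $k$ from the parameters when it is fixed. The symbol $\lambda^{q+}$ stands for $\lambda^q\rho^{-C}=\lambda^{q+C/K}$. It absorbs the constants $C_K$ and the powers of $N$, since $N_1$ is large. Only finitely many exponents $C/K$ will occur, and we take $K$ so large that they are all below $1/100$.

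Let $\chi:\RR\to[0,1]$ be smooth and nondecreasing, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Let $\alpha_*\in C^\infty_c(B_1)$ be real, nonzero and odd in its second variable. With $y=x-(2\rho,0)$, define on the disc $|y|\le\rho$
\begin{gather*}
h_k=\nabla^\perp\Big(L\,y_1y_2\,\chi\big(N^{\sigma-1}\log(\rho/|y|)\big)\Big),\\
\alpha^0=\frac1N\,\alpha_*\Big(\frac{y-(r/2,0)}{\rho^2}\Big),\qquad H^0=-\frac{\alpha^0\cos(\lambda y_1)}{\lambda^3Ly_1},\\
w_k=(w_k^+,w_k^-)=-\Big(L\nabla^\perp H^0,\ \nabla^\perp\big(LH^0+h_k\cdot\nabla H^0\big)\Big).
\end{gather*}
We copy these objects to the three images of the disc under the powers of $J$, and extend them by zero. The fields $h_k$ and $w_k$ are smooth, fully equivariant and supported in $\{\rho_k\le|x|\le3\rho_k\}$. In the \emph{core} $|y|\le r$, which contains the support of $\alpha^0$, we have $h_k=L(-y_1,y_2)$. Since $y_1y_2$ is harmonic, a direct computation gives
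\begin{equation}\label{hk}
|\rot h_k|\le CN^{2\sigma-1},\qquad|h_k|\le CL\rho,\qquad|\nabla h_k|\le\tfrac12C_0L,\qquad\|h_k\|_{H^m}\le CLr^{2-m}\le\rho^{2-m-1/K}
\end{equation}
for $3\le m\le30$, with a fixed constant $C_0\geq 2$. Our data are, in Els\"asser variables,
\begin{equation}\label{data}
V^{\rm in}=\sum_{k\ge1}\big((h_k,0)+w_k\big).
\end{equation}

\begin{lem}\label{regdata}
We have $\|\rot V^{\rm in}\|_{C^s_{\log}}\le C_KN_1^{-\sigma}$.
\end{lem}

\begin{proof}
Let $f$ be the curl of the $k$-th term. Since $|\nabla w_k|\le C/N$, we have $|f|\le CN^{2\sigma-1}$. Moreover $|\nabla f|\le\lambda^2$. Use the first bound for distances larger than $\lambda^{-4}$ and the second one for smaller distances. This gives $\|f\|_{C^s_{\log}}\le C_KN^{s+2\sigma-1}=C_KN^{-\sigma}$, and we sum over $k$.
\end{proof}

For $k\ge0$, let $V_k=(Z_k,z_k)$ be the smooth solution with data
$$V_k(0)=\sum_{i\le k+1}(h_i,0)+\sum_{i\le k}w_i.$$
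We shall prove by induction that it exists on $[0,T_k]$ and satisfies there
\begin{equation}\label{ind}
\left\{\begin{array}{l}
\|V_k\|_{H^{30}}\le\rho_{k+1}^{-30},\qquad\|\nabla Z_k\|_\infty\le C_0L_{k+1},\\[1mm]
|\nabla(Z_k-h_{k+1})|\le\rho_{k+1}^{1/2}\quad\hbox{in }B_{3\rho_{k+1}},\\[1mm]
\|\nabla z_k\|_\infty\le1-2^{-k}\quad\hbox{for }t\le T_{k+1}.
\end{array}\right.
\end{equation}
This is true for $k=0$, since $V_0=(h_1,0)$ is stationary.

\subsection{Propagation of one wave}
Let $k\ge1$ and assume \eqref{ind} at rank $k-1$. In this subsection we write $(Z,z)=V_{k-1}$, we denote by $p$ its pressure, and $t\in[0,T_k]$. As in \cite{FR}, we describe a perturbation by a displacement $\eta=\nabla^\perp H$. Set $W=(W^+,W^-)$ with
\begin{equation}\label{W}
W^+=\nabla^\perp D_ZH=D_Z\eta-\eta\cdot\nabla Z,\qquad W^-=\nabla^\perp D_zH=D_z\eta-\eta\cdot\nabla z,
\end{equation}
where we used \eqref{bracket}. The energy of the wave will be measured by
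$$e_k=\lambda^{-2}\|\alpha^0\|_2^2=4\|\alpha_*\|_2^2\,\lambda^{-2}N^{-2}\rho^4,\qquad\hbox{so that}\quad e_k^{-1}\le\lambda^{2+}.$$

\begin{lem}\label{WKB}
There are a smooth function $H$ and a smooth field of symmetric matrices $S$, supported in $B_{3\rho}$, with $\eta$ and $S$ fully equivariant, such that the following holds.
\begin{enumerate}
\item $|H|+|D_ZH|\le\lambda^{-3+}$ and $|\nabla W^-|\le CN^{-1}e^{Lt}$. For $0\le l\le10$,
$$|\nabla^l\eta|+|\nabla^lW^+|\le\lambda^{l-2+},\qquad|\nabla^lW^-|\le\lambda^{l-1+}.$$
\item $|X\cdot\nabla Y|\le\lambda^{-3+}$ for all $X,Y\in\{\eta,W^+,W^-\}$, except for $X=Y=W^-$.
\item $V_{k-1}+W$ solves \eqref{Els}, modulo gradients, with errors bounded by $\lambda^{-3+}$ in $L^2$. Moreover $\|W(0)-w_k\|_2\le\lambda^{-3+}$.
\item $\big|\|W^-\|_2^2-\frac12e_k\big|+\|W^--\Div S\|_{H^{-1}}\le\lambda^{-3+}$ and $\|S\|_1\le CNe^{-Lt}e_k$.
\end{enumerate}
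\end{lem}

\begin{proof}
We work near $(2\rho,0)$ and extend the result by rotation.

$\bullet$ {\it The phase.} Define $\phi$ and $\alpha$ by
$$D_Z\phi=D_Z\alpha=0,\qquad\phi(0)=y_1,\quad\alpha(0)=\alpha^0,$$
and set $\xi=\nabla\phi$ and $\nu=D_z\phi$. Since $Z$ vanishes at the origin, \eqref{ind} gives $|Z-h_k|\le3\rho^{3/2}$ in $B_{3\rho}$. Consider a trajectory of $Z$ issued from the support of $\alpha^0$. While it remains in the core, its distance to the point $y=(\frac r2e^{-Lt},0)$ is at most $4\rho^{3/2}e^{Lt}\le4N^3\rho^{3/2}\ll r$. It therefore stays in the core up to time $T_k$. Along it we have $\dot\xi={\rm diag}(L,-L)\xi+O(\rho^{1/2}|\xi|)$ and $\xi(0)=(1,0)$. Moreover $D_Z\nu=D_zD_Z\phi=0$ and $\nu(0)=Ly_1$. Consequently
\begin{equation}\label{xi}
\tfrac12e^{Lt}\le|\xi|\le2e^{Lt},\qquad\nu\ge r/4\qquad\hbox{on the support of }\alpha.
\end{equation}

$\bullet$ {\it The amplitudes.} From \eqref{W}, \eqref{Els} and the commutation of $D_Z$ and $D_z$, we find that the two linearized equations have the same left-hand side:
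\begin{equation}\label{Gal}
D_zW^++W^-\cdot\nabla Z=D_ZW^-+W^+\cdot\nabla z=\cG\eta,\qquad\cG=D_zD_Z+\nabla^2p.
\end{equation}
Write $\{F\}={\rm Re}(Fe^{i\lambda\phi})$. Since $D_Z\phi=0$, we have $\cG\{F\}=\{i\lambda\nu D_ZF+\cG F\}$. We look for $H$ and a pressure $\pi$ in the form
$$H=\lambda^{-3}\{A_0+\lambda^{-1}A_1\},\qquad\pi=\lambda^{-2}\{\Pi_0+\lambda^{-1}\Pi_1\}.$$
The terms of order $\lambda^{-1}$ and $\lambda^{-2}$ in $\cG\eta+\nabla\pi$ vanish provided that
\begin{align*}
\nu D_Z(A_0\xi^\perp)-i\Pi_0\xi&=0,\\
\nu D_Z(A_1\xi^\perp)-i\Pi_1\xi&=i\nu D_Z\nabla^\perp A_0+i\cG(A_0\xi^\perp)+\nabla\Pi_0.
\end{align*}
The components along $\xi$ define $\Pi_0$ and $\Pi_1$. Those along $\xi^\perp$ are transport equations, because $\xi^\perp\cdot D_Z(A\xi^\perp)=|\xi|D_Z(|\xi|A)$. We solve the first one by $A_0=-\alpha/(\nu|\xi|)$, and the second one with $A_1(0)=0$. All these functions vanish outside the support of $\alpha$, and $H$ is odd in $y_2$ by symmetry.

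By \eqref{ind} and the equations, the space-time derivatives of $Z$, $z$ and $\nabla p$ of order at most $20$ are bounded by $\rho^{-C}$. In addition $\int_0^{T_k}\|\nabla Z\|_\infty dt\le C\log N$. The usual transport estimates and \eqref{xi} then bound $\xi$, $\nu$, $A_0$, $A_1$, $\Pi_0$, $\Pi_1$ and their derivatives of order at most $12$ by $\rho^{-C}=\lambda^{0+}$, on the support of $\alpha$.

$\bullet$ {\it The estimates.} Below, $F_i$ denote amplitudes whose derivatives of order at most $10$, and $11$ for $F_1,F_2,F_3$, are bounded by $\lambda^{0+}$. We have
$$H=\lambda^{-3}\{F_1\},\qquad D_ZH=\lambda^{-3}\{F_2\},\qquad D_zH=\lambda^{-2}\{F_3\},$$
and more precisely
\begin{equation}\label{lead}
W^-=\lambda^{-1}\alpha\cos(\lambda\phi)\,\xi^\perp/|\xi|+\lambda^{-2}\{F_4\}.
\end{equation}
With \eqref{xi}, this proves (1). If $X=\nabla^\perp\{F_i\}$ and $Y=\nabla^\perp\{F_l\}$, then $X\cdot\nabla\phi=\{\xi\cdot\nabla^\perp F_i\}$ is bounded by $\lambda^{0+}$. Hence $|X\cdot\nabla Y|\le\lambda^{2+}$, which proves (2).

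The errors in (3) are $\cG\eta+\nabla\pi+W^\mp\cdot\nabla W^\pm$, and they are bounded by $\lambda^{-3+}$. At $t=0$ we have $H=H^0$, $D_Z|\xi|=L$ and $D_z=D_Z-h_k\cdot\nabla$ in the core. Therefore $D_ZA_0=-LA_0$ at that time, and
$$W^\pm(0)-w_k^\pm=\lambda^{-4}\nabla^\perp\{D_ZA_1\}.$$
This proves (3). Finally, set
$$S=\lambda^{-2}\alpha\sin(\lambda\phi)\,|\xi|^{-3}\big(\xi^\perp\otimes\xi+\xi\otimes\xi^\perp\big).$$
By \eqref{lead}, $W^--\Div S=\lambda^{-2}\{F_5\}$. One integration by parts in the direction $\xi$ bounds this field by $\lambda^{-3+}$ in $H^{-1}$. It also gives $|\int\alpha^2\cos(2\lambda\phi)dx|\le\lambda^{-1+}$. The Lebesgue norms of $\alpha$ are conserved and $\|\alpha^0\|_1\le CN\|\alpha^0\|_2^2$, so (4) follows.
\end{proof}

\subsection{A sequence of smooth solutions}

\begin{prop}\label{seq}
For every $k\ge0$, the solution $V_k$ is smooth on $[0,T_k]$ and satisfies \eqref{ind}. For $k\ge1$, with $W$ given by Lemma \ref{WKB}, we have on $[0,T_k]$
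\begin{equation}\label{diff}
V_k-V_{k-1}=W+P,\qquad\|P\|_2\le\lambda_k^{-3+},\qquad\|P\|_{H^1\cap L^\infty}\le\lambda_k^{-\frac95+},
\end{equation}
and
\begin{equation}\label{gap}
E(V_k)-E(V_{k-1})\ge e_k/5.
\end{equation}
\end{prop}

\begin{proof}
Assume \eqref{ind} at rank $k-1$. We shall apply Proposition \ref{stability} twice on $[0,T_k]$, with the parameters $(C_0L_{k+1},C\Omega_k)$ and the corrector $G=\nabla\eta$. Here $\kappa^2=C_K/(N\log N)$ and $T_k\Omega_k\le3N\log^2N$. Thus $\log\Theta\le C_KN^{1-1/58}\log^2N$, and
\begin{equation}\label{Theta}
\Theta\le\rho_k^{-1}=\lambda^{0+}.
\end{equation}
Note also that $|G|\le\lambda^{-1+}$ and $|\nabla G|\le\lambda^{0+}$.

$\bullet$ {\it Adding the wave.} Take $V_a=V_{k-1}+W$ and $V^0=V_{k-1}(0)+w_k$. By \eqref{ind} and Lemma \ref{WKB}, $|\nabla Z_a|\le C_0L_k+1$ and $|\nabla z_a|\le C\Omega_k$. Differentiating the second identity of \eqref{W} gives
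$$|(\partial_t+z_a\cdot\nabla)G-\nabla z_a|\le|\nabla z_{k-1}|+\lambda^{-1+}\le2.$$
So Proposition \ref{stability} applies with $\EE=\lambda^{-3+}$ and $M=\lambda^{9+}$. It yields a smooth solution $V^\flat=(Z^\flat,z^\flat)$ on $[0,T_k]$ such that $V^\flat-V_a$ obeys the bounds \eqref{diff} and
$$\|V^\flat-V_a\|_{W^{1,\infty}}\le\lambda^{-\frac35+},\qquad\|V^\flat\|_{H^{30}}\le\lambda^{30}.$$

$\bullet$ {\it Adding the next stationary state.} Let $\varrho=\rho_{k+1}=\lambda^{-K}$. Take now $V_a=V^\flat+(h_{k+1},0)$ and $V^0=V_a(0)=V_k(0)$. This pair is again unbalanced with corrector $G$, and $|\nabla Z_a|\le C_0L_k+2+\frac12C_0L_{k+1}$. Its errors are
$$F^+=z^\flat\cdot\nabla h_{k+1},\qquad F^-=h_{k+1}\cdot\nabla z^\flat.$$
By Lemma \ref{flat},
\begin{equation}\label{small}
|V^\flat|\le C\lambda^{30}\varrho^2,\qquad|\nabla V^\flat|\le C\lambda^{30}\varrho\qquad\hbox{in }B_{3\varrho}.
\end{equation}
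In view of \eqref{hk}, we may take $\EE=\varrho^{3-C/K}$ and $M=\varrho^{-8-C/K}$. Hence $V_k$ is smooth on $[0,T_k]$ and
$$\|V_k-V_a\|_{H^1\cap W^{1,\infty}}\le\varrho^{3/4},\qquad\|V_k\|_{H^{30}}\le\varrho^{-30}.$$
Together with \eqref{small}, this gives the first two lines of \eqref{ind}. The third one holds because, by \eqref{times}, $|\nabla(z_k-z_{k-1})|\le CN^{-1/2}\le2^{-k}$ for $t\le T_{k+1}$. As $\|h_{k+1}\|_{H^1\cap L^\infty}\le\varrho^{3/4}$, we also obtain \eqref{diff}.

To prove \eqref{gap}, we compute the energies at $t=0$. Pieces with different indices have disjoint supports. Moreover $\int h_k\cdot w_k^+dx=0$, since $h_k$ is irrotational in the core. So the difference is at least $\frac12\|w_k^-\|_2^2$, and we conclude by (3) and (4) of Lemma \ref{WKB}.
\end{proof}

Summing \eqref{diff} shows that $|V_k|\le\frac12$ for all $k$. The magnetic field of $V_k$ is frozen, and its vorticity is transported wherever this field vanishes. Both therefore remain supported in $B_1$. Note also that $E(V_k)$ increases to $E_0=E(V^{\rm in})$.

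\section{Damping of the waves}\label{damp}

We now pass from $V_k$ to $V_{k-1}$ during the interval $I_k=(T_{k+1},T_k]$. Fix a sequence $\varsigma=(\varsigma_k)_{k\ge1}$ with values in $\{1,2\}$, which selects the moment of each transition. For $k\ge1$ and $t\in I_k$, define
$$\delta=\frac{e_{k+1}}{e_k},\qquad\theta(t)=\delta\Big(\big(1+\delta^{-1}\big)^{\chi(L_k(t-T_k)+\varsigma_k)}-1\Big),\qquad\cD(t)=e_{k+1}+\theta(t)e_k=(\theta+\delta)e_k.$$
On $I_0=(T_1,1)$ we set $\cD=e_1$. The function $\theta$ increases from $0$ to $1$, and $\dot\theta$ is supported in $[T_k-2/L_k,T_k]$. Since $\log(1+\delta^{-1})\le C_KN_k$, we have
\begin{equation}\label{theta}
0\le\dot\theta\le C_KLN(\theta+\delta),\qquad|\ddot\theta|+\dot\theta^2\le C_K(LN)^2(\theta+\delta).
\end{equation}
The quantity $\cD$ is the reserve of energy. It satisfies $\cD(t')\le2\cD(t)$ for $t'\le t$.

\begin{prop}\label{sub}
For each $\varsigma$ there is a subsolution $(V,R)$ such that $V(t)\to V^{\rm in}$ in $H^{-1}$ as $t\to0$, and
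$$E(V)+4\|R\|_1\le E_0-\cD/6\quad\hbox{on }I.$$
Moreover $\|b-(1-\theta)b_k-\theta b_{k-1}\|_2\le\cD$ on $I_k$ for $k\ge1$, where $b_k$ is the magnetic field of $V_k$.
\end{prop}

\begin{proof}
On $I_k$, $k\ge1$, let $\Delta=(\Delta^+,\Delta^-)=V_k-V_{k-1}=W+P$ and
$$V^\theta=(Z^\theta,z^\theta)=(1-\theta)V_k+\theta V_{k-1},\qquad\overline V=(\overline Z,\overline z)=V^\theta-\dot\theta\,(\eta,\eta).$$
On $I_0$ let $\overline V=V_0$. Then $\overline V$ is smooth on $I\times\RR^2$. The term $\dot\theta\eta$ is the velocity needed to undo the displacement of the magnetic lines. The point of the following computation is that each error carries a factor $\theta$, $\dot\theta$ or $\ddot\theta$. By \eqref{theta},
\begin{equation}\label{absorb}
\big(\theta+\dot\theta+|\ddot\theta|+\dot\theta^2\big)\lambda^{-\frac{14}5+}\le\lambda^{-1/2}\cD.
\end{equation}
We shall also use that, by Lemma \ref{WKB} and \eqref{diff},
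\begin{equation}\label{bil}
\|X\cdot\nabla Y\|_2\le\lambda^{-\frac{14}5+}\quad\hbox{for }X,Y\in\{\eta,\Delta^+,\Delta^-\},\ \hbox{except for }X=Y=\Delta^-.
\end{equation}

$\bullet$ {\it The induction equation.} By \eqref{W}, $[Z_{k-1}-z_{k-1},\eta]=W^+-W^-$. Since $V_k$ and $V_{k-1}$ are exact solutions,
\begin{align*}
2\cI(\overline V)&=-\dot\theta(\Delta^+-\Delta^-)+\theta(1-\theta)[\Delta^+,\Delta^-]+\dot\theta[Z^\theta-z^\theta,\eta]\\
&=-\dot\theta(P^+-P^-)+\theta(1-\theta)[\Delta^+,\Delta^-]+\dot\theta(1-\theta)[\Delta^+-\Delta^-,\eta].
\end{align*}
It follows from \eqref{diff}, \eqref{bil} and \eqref{absorb} that
\begin{equation}\label{Ierr}
\|\cI(\overline V)\|_2\le\lambda_k^{-1/2}\cD\quad\hbox{on }I_k.
\end{equation}

$\bullet$ {\it The momentum equation.} In the same way,
$$\cM(\overline V)\simeq-\dot\theta\Delta^+-\theta(1-\theta)\Delta^-\cdot\nabla\Delta^+-\ddot\theta\eta-\dot\theta\big(\partial_t\eta+z^\theta\cdot\nabla\eta+\eta\cdot\nabla Z^\theta\big)+\dot\theta^2\eta\cdot\nabla\eta.$$
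By \eqref{W}, the expression in the last parentheses equals
$$W^-+\eta\cdot\nabla(Z_{k-1}+z_{k-1})+(1-\theta)\big(\Delta^-\cdot\nabla\eta+\eta\cdot\nabla\Delta^+\big).$$
The fields $\Delta^+$, $\eta$ and $\eta\cdot\nabla(Z_{k-1}+z_{k-1})$ are bounded by $\lambda^{-3+}$ in $H^{-1}$. This comes from \eqref{diff}, from the bounds on $H$ and $D_ZH$, and from the identity $\eta\cdot\nabla u=\nabla^\perp\cdot(H\nabla u)$ for scalar $u$. Using (4) of Lemma \ref{WKB}, \eqref{bil} and \eqref{absorb}, we arrive at
\begin{equation}\label{Merr}
\cM(\overline V)\simeq-\Div(\dot\theta S)+f,\qquad\|f\|_{H^{-1}}\le\lambda_k^{-1/2}\cD.
\end{equation}
Both $\dot\theta S$ and $f$ are equivariant and vanish at the ends of $I_k$. We set them equal to zero on $I_0$. On the support of $\dot\theta$ we have $Ne^{-Lt}\le C/\Omega_k$. So the main stress costs only a small fraction of the reserve:
\begin{equation}\label{cost}
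\|\dot\theta S\|_1\le C_K\frac{L_kN_k}{\Omega_k}(\theta+\delta)e_k=\frac{C_K}{\log N_k}\cD.
\end{equation}

$\bullet$ {\it The energy.} By convexity and \eqref{gap},
$$E(V^\theta)\le E(V_k)-\theta e_k/5\le E_0-\cD/5.$$
Moreover $|\int\eta\cdot(Z^\theta+z^\theta)dx|\le C\|H\|_2\|\nabla V^\theta\|_2\le\lambda^{-3+}$ and $\|\eta\|_2^2\le\lambda^{-4+}$. Hence, on the whole of $I$,
\begin{equation}\label{Eerr}
E(\overline V)\le E_0-\cD/5+\lambda_1^{-1/2}\cD.
\end{equation}

$\bullet$ {\it Restoring the induction equation.} We keep $Z=\overline Z$ and correct only the magnetic field. In this way the correction is transported by the variable which has the smaller gradient. We have $|Z|\le1$, and \eqref{ind} gives
$$\|\nabla Z(t)\|_\infty\le C_0L_{k+1}+1\le N_k\quad\hbox{for }t>T_{k+1},\ k\ge1.$$
So the propagator $\mathcal U(t,t')$ of the equation $\partial_t\beta+[Z,\beta]=0$ has norm at most $\rho_k^{-1}$ in $L^2$ when $T_{k+1}<t'\le t<1$. Define
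$$\beta(t)=-\int_0^t\mathcal U(t,t')\,\cI(\overline V)(t')\,dt'.$$
By \eqref{Ierr} the integral converges in $L^2$, and
$$\|\beta(t)\|_2\le2\cD(t)\sum_{k\ge1}\rho_k^{-1}\lambda_k^{-1/2}\le\lambda_1^{-1/3}\cD(t).$$
The field $\beta\in C(I;L^2)$ is divergence-free and equivariant. It is supported in $\overline B_2$, because $\cI(\overline V)$ is supported in $\overline B_1$. By construction $V=(\overline Z,\overline z-2\beta)$ is a frozen pair, and
$$\cM(V)\simeq-\Div(\dot\theta S)+\widetilde f,\qquad\widetilde f=f-2\Div(Z\otimes\beta),\qquad\|\widetilde f\|_{H^{-1}}\le C\lambda_1^{-1/3}\cD.$$
Outside $\overline B_2$ we have $z=Z$ and $\rot Z=0$, so $\rot\cM(V)$ vanishes there, and so does $\rot\widetilde f$. Lemma \ref{antidiv} shows that $V$ and $R=\dot\theta S-\mathcal R_2\widetilde f$ form a subsolution. By \eqref{cost} and \eqref{Eerr},
$$E(V)+4\|R\|_1\le E_0-\Big(\frac15-\frac{C_K}{\log N_1}-C\lambda_1^{-1/3}\Big)\cD\le E_0-\cD/6.$$

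Finally, the $V_k$ are uniformly bounded in $L^2\cap L^\infty$, so the equations give $\|V_k(t)-V_k(0)\|_{H^{-1}}\le Ct$. Since $V_k(0)\to V^{\rm in}$ in $L^2$ and $\sup_{I_k}\|V-V_k\|_2\to0$, the data are attained in $H^{-1}$.
\end{proof}

\section{Proofs of the main results}\label{proofs}

\subsection{Proof of Proposition \ref{WS}}
This is a variant of the classical relative energy argument. Let $V$ be a Yudovich solution. It is bounded in $H^1\cap W^{1,4}$, hence Lipschitz in time with values in $L^2$, and it conserves energy. Let $V_\ell$ be its mollification in space at scale $\ell<\frac12$. Then
$$\|V-V_\ell\|_2\le C\ell,\qquad\|\nabla V_\ell\|_\infty\le C|\log\ell|,$$
where $C$ now depends on $V$. By the commutator identity of \cite{CET}, $V_\ell$ solves \eqref{Els} with an error $F_\ell$ such that $\|F_\ell\|_2\le C\ell\|\nabla V\|_4^2\le C\ell$.

Let $V'$ be a weak solution with the same data and $E(V')\le E_0$. Testing its equations against $V_\ell$, we find that $Q=\|V'-V_\ell\|_2^2$ satisfies
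$$Q(t)\le Q(0)+C\int_0^t\big(\|\nabla V_\ell\|_\infty Q+\|F_\ell\|_2Q^{1/2}\big)dt'.$$
Thus $Q(t)\le C\ell^{2-Ct}$. Letting $\ell\to0$ gives $V'=V$ for $t\le1/C$. At the end of this interval $E(V')=E_0$, so the argument can be repeated up to time $T$.\qed

\subsection{Proof of Theorem \ref{main}}
We take the data \eqref{data}. They are smooth outside the origin and supported in $\overline B_{3\rho_1}$. By Lemma \ref{regdata} they have the required size when $N_1$ is large. Set $d(t)=\frac1{14}\int_0^t\cD(t')dt'$, so that $0<d\le\cD/7$ on $I$. Let $e$ be continuous with $E_0-d\le e\le E_0$.

For each $\varsigma$, the subsolution of Proposition \ref{sub} satisfies \eqref{strict}. We apply Proposition \ref{CI} with $\EE=d$ and obtain a solution $V^\varsigma$ on $I$ with energy $e$. As $t\to0$, it converges to $V^{\rm in}$ in $H^{-1}$ and its energy tends to $E_0$. The convergence therefore holds in $L^2$, and $V^\varsigma$ is a weak solution on $[0,1)$.

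Let $t_k=T_k-1/L_k$. Then $\theta(t_k)=0$ if $\varsigma_k=1$, and $\theta(t_k)=1$ if $\varsigma_k=2$. By \eqref{diff} and Lemma \ref{WKB}, $\|b_k-b_{k-1}\|_2\ge\frac14\sqrt{e_k}$. As $\cD\le2e_k$ on $I_k$, we deduce that
$$\varsigma_k\ne\varsigma'_k\quad\Longrightarrow\quad\|b^\varsigma(t_k)-b^{\varsigma'}(t_k)\|_2\ge\tfrac14\sqrt{e_k}-8e_k>0.$$
There is a continuum of sequences, any two of which differ at infinitely many places. Since $t_k\to0$, this proves Part I.

If a Yudovich solution existed on some $[0,T)$, all the $V^\varsigma$ would coincide with it near $t=0$ by Proposition \ref{WS}. This proves Part II.\qed

\subsection{Proof of Corollary \ref{generic}}
Let $\mathcal F_n\subset\mathcal Y$ be the set of data having a Yudovich solution on $[0,1/n)$ with $\|(\omega,j)\|_{L^2\cap L^\infty}\le n$. It is invariant under translations. It also contains every element of $\mathcal Y$ which is the weak $L^2$ limit of a sequence of $\mathcal F_n$. Indeed, the corresponding solutions are bounded in $H^1\cap L^\infty$ and uniformly Lipschitz in time with values in $L^2$. A subsequence converges in $C_tL^2_{\rm loc}$, and the limit is a solution with the same bounds. In particular $\mathcal F_n$ is closed.

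Suppose that $\mathcal F_n$ contains a ball centered at $U$. Let $U^{\rm in}$ be data given by Theorem \ref{main}, with $\EE_0$ so small that $U+U^{\rm in}(\cdot-x_0)$ lies in this ball for every $x_0$. Then $U(\cdot+x_0)+U^{\rm in}\in\mathcal F_n$. Letting $|x_0|\to\infty$ gives $U^{\rm in}\in\mathcal F_n$, which contradicts Part II. So each $\mathcal F_n$ is nowhere dense, and their union is the set in question.\qed

\section{Convex integration with a frozen field}\label{convex}

It remains to prove Proposition \ref{CI}. We keep the induction equation exact by acting with area-preserving diffeomorphisms, as is done in three dimensions in \cite{EPP,GS1}. Our profiles are concentrated and move quickly, two devices which appear in \cite{BV,MS}. Their role here is that a fast pulse crosses the magnetic lines before it has time to bend them much.

\subsection{Addition of one oscillation}
Let $\mathcal Q=(0,\infty)^2$. Given $a\in C^\infty_c(I\times\mathcal Q)$ and a unit vector $\zeta$, we denote by $R_{a,\zeta}$ the equivariant matrix field equal to $a^2\zeta\otimes\zeta$ on $\mathcal Q$. We denote by $I_a$ the projection of the support of $a$ on $I$.

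\begin{lem}\label{step}
Let $V$ be a frozen pair and $\delta>0$. There are a frozen pair $V'$ and an equivariant field of symmetric matrices $R'\in C(I;L^1)$, with $V'=V$ and $R'=0$ for $t\notin I_a$, such that
\begin{gather*}
\cM(V')\simeq\cM(V)+\Div(R_{a,\zeta}+R'),\\
\|R'\|_1+\|V'-V\|_{H^{-1}}+\|b'-b\|_2+\Big|E(V')-E(V)-\int\tr R_{a,\zeta}\,dx\Big|\le\delta.
\end{gather*}
\end{lem}

\begin{proof}
We modify $V$ on the support of $a$ and extend the modification by reflection. Constants may depend on $V$ and $a$. Write $\zeta=n^\perp$. Let $c$ be a large speed, with $c>2|Z|$ on the support of $a$. Choose a smooth $1$-periodic function $\Gamma$ such that $g=\Gamma''$ satisfies
$$\int_0^1g^2=1,\qquad\int_0^1|g|\le c^{-2}.$$
For a small $\tau>0$, set
$$\vartheta=\frac{n\cdot x-ct}\tau,\qquad q=\frac a{Z\cdot n-c}.$$
Thus $|q|\le C/c$. The symbols $O(\tau)$ and $o(1)$ refer to the limit $\tau\to0$ with $c$ and $g$ fixed, and they are uniform in time.

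$\bullet$ {\it Averaging.} If $F$ is continuous and $1$-periodic and $u\in C(I_a;L^1)$, then
$$\int uF(\vartheta)dx=\int_0^1F\cdot\int u\,dx+o(1)$$
by the Riemann--Lebesgue lemma. If $F$ has mean zero and $u\in C(I_a;L^2)$ is compactly supported, it follows that $uF(\vartheta)=o(1)$ in $H^{-1}$. The same holds for a smooth function of $(t,x,\vartheta)$, compactly supported in $x$, periodic and of mean zero in $\vartheta$. Finally, if $F$ is smooth with mean zero and $M\in C(I_a;L^2)$ is a compactly supported matrix field, then
\begin{equation}\label{osc}
Mn=0\quad\Longrightarrow\quad\Div(F(\vartheta)M)=o(1)\quad\hbox{in }H^{-1}.
\end{equation}
Indeed, for smooth $M$ this divergence is $F(\vartheta)\Div M$, and the general case follows by density.

$\bullet$ {\it The new fields.} For fixed $t$, let $Y(t,\cdot)$ be the time-one map of the vector field $\tau^2\nabla^\perp(q\Gamma(\vartheta))$. Define
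$$Z'=(\partial_tY+Z\cdot\nabla Y)\circ Y^{-1},\qquad b'=(b\cdot\nabla Y)\circ Y^{-1},\qquad z'=Z'-2b'.$$
These fields are divergence-free because $Y$ preserves area. Write $b=\nabla^\perp\psi$. The equation $\cI(V)=0$ says that $D_Z\psi$ does not depend on $x$. Now $b'=\nabla^\perp\psi'$ with $\psi'=\psi\circ Y^{-1}$, and $D_{Z'}\psi'=(D_Z\psi)\circ Y^{-1}$. Hence $V'$ is a frozen pair.

Along the flow defining $Y$, the pair $(x,\vartheta)$ moves with velocity
$$\big(\tau q\Gamma'(\vartheta)\zeta+\tau^2\Gamma(\vartheta)\nabla^\perp q,\ \ \tau\Gamma(\vartheta)\,n\cdot\nabla^\perp q\big).$$
This field is smooth in $(t,x,\vartheta,\tau)$, periodic in $\vartheta$, and zero for $\tau=0$. Therefore $Y$ and $Y^{-1}$ change both $x$ and $\vartheta$ by $\tau$ times a smooth function of $(t,x,\vartheta,\tau)$, periodic in $\vartheta$. The leading term of $Y-x$ is $\tau q\Gamma'(\vartheta)\zeta$. Since $(Z\cdot n-c)q=a$, the chain rule gives
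$$Z'-Z=ag(\vartheta)\zeta+\tau U_1(t,x,\vartheta)+\tau^2U_2(t,x,\vartheta,\tau),$$
with $U_1,U_2$ smooth, compactly supported in $(t,x)$ and periodic in $\vartheta$. Similarly, as $b\circ Y^{-1}=b+o(1)$ in $L^2$, we have in $L^2$
$$b'=b+q(n\cdot b)g(\vartheta)\zeta+o(1),\qquad z'=z+\widetilde a\,g(\vartheta)\zeta+o(1),$$
where $\widetilde a=a-2q\,n\cdot b$ satisfies $\|\widetilde a-a\|_2\le C/c$. By averaging, we get $\|V'-V\|_{H^{-1}}=o(1)$ and $\|b'-b\|_2\le C/c+o(1)$. The energy contained in $\mathcal Q$ increases by $\frac12(\|a\|_2^2+\|\widetilde a\|_2^2)+o(1)$, which is within $C/c+o(1)$ of $\|a\|_2^2$.

$\bullet$ {\it The new stress.} Let $\Sigma=\zeta\otimes n+n\otimes\zeta$, so that $\Sigma n=\zeta$. Writing $g$ for $g(\vartheta)$, we have
$$\partial_t(Z'-Z)+c\Div(ag\Sigma)=g\,\partial_ta\,\zeta+cg\,\Sigma\nabla a-c\,\partial_\vartheta U_1+O(\tau),$$
and this is $o(1)$ in $H^{-1}$. Next, in $L^2$,
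$$Z'\otimes z'-Z\otimes z=g\big(a\,\zeta\otimes z+\widetilde a\,Z\otimes\zeta\big)+a\widetilde a\,g^2\,\zeta\otimes\zeta+o(1).$$
The matrices $\zeta\otimes z-(z\cdot n)\Sigma$, $Z\otimes\zeta$ and $\zeta\otimes\zeta$ all annihilate $n$. Applying \eqref{osc} with $F=g$ and $F=g^2-1$, we obtain on $\mathcal Q$
$$\cM(V')-\cM(V)=\Div\big(a^2\zeta\otimes\zeta+M\big)+f,\qquad M=a(\widetilde a-a)\zeta\otimes\zeta+ag\,(z\cdot n-c)\Sigma.$$
Here $f$ is continuous in time with values in $H^{-1}$, vanishes outside the support of $a$, and is $o(1)$ in $H^{-1}$. The matrix $M$ is symmetric, and averaging gives $\|M\|_1\le C/c+o(1)$ by the choice of $g$. We extend $M$ and $f$ by reflection and set $R'=M+\mathcal R_rf$, with $r$ so large that $I\times B_r$ contains the support of $a$. It suffices to choose $c$ large and then $\tau$ small.
\end{proof}

\subsection{Proof of Proposition \ref{CI}}
We first prove the following claim. \emph{If $(V,R)$ satisfies \eqref{strict} and $\EE$ is positive and continuous on $I$, there is a subsolution $(V',R')$ satisfying \eqref{strict} and}
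\begin{equation}\label{stage}
E(V')>e-\EE,\qquad\|V'-V\|_{H^{-1}}+\|b'-b\|_2\le\EE.
\end{equation}

We may assume that $\EE<e-E(V)-4\|R\|_1$. There is then a positive continuous function $\mu(t)$ such that the nonnegative matrix field
$$\widetilde R=R+\big(|R|+\mu(t){\bf1}_{B_1}\big){\rm Id}$$
satisfies $E(V)+\int\tr\widetilde R\,dx=e-\EE/2$. Note that $\Div\widetilde R\simeq\Div R$. We can find a sequence $(a_i,\zeta_i)$, with the sets $I_{a_i}$ locally finite in $I$, such that
$$\Big\|\widetilde R-\sum_iR_{a_i,\zeta_i}\Big\|_1\le\EE/100.$$
To see this, first approximate $\widetilde R$ by $\sum_l\chi_l^2(t)\widetilde R(t_l)$, where $\sum_l\chi_l^2=1$ is a fine, smooth and locally finite partition of unity on $I$. Then approximate each $\widetilde R(t_l)$ in $L^1(\mathcal Q)$ by a simple function with nonnegative values. Diagonalize these values, and approximate the characteristic functions in $L^2$ by elements of $C_c^\infty(\mathcal Q)$.

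Apply Lemma \ref{step} successively to all the $(a_i,\zeta_i)$, $i\ge1$, with tolerances $2^{-i}\min_{I_{a_i}}\EE/100$, and call $R_i'$ the errors. On a compact time interval only finitely many steps act. We obtain a frozen pair $V'$, which forms a subsolution with
$$R'=\widetilde R-\sum_i(R_{a_i,\zeta_i}+R_i').$$
Since $\|R'\|_1\le\EE/50$ and $|E(V')-e+\EE/2|\le\EE/25$, the claim follows.

We now iterate, starting from $(V^{(0)},R^{(0)})=(V,R)$. To pass from $V^{(l)}$ to $V^{(l+1)}$ we use a tolerance $\EE_l\le4^{-l-1}\min(\EE,1)$. All the iterates are bounded in $L^2$, and $V^{(l)}$ maps compact time intervals to compact subsets of $L^2$. By the $H^{-1}$ bound in \eqref{stage}, we can thus take the function $\EE_l$ so small that
$$\big|\langle V^{(l)},V^{(l+1)}-V^{(l)}\rangle\big|\le4^{-l}\quad\hbox{on }I.$$
For $l\ge1$ we then have $4\|R^{(l)}\|_1<e-E(V^{(l)})<4^{-l}$ and
$$\tfrac12\|V^{(l+1)}-V^{(l)}\|_2^2=E(V^{(l+1)})-E(V^{(l)})-\langle V^{(l)},V^{(l+1)}-V^{(l)}\rangle\le2\cdot4^{-l}.$$
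So $V^{(l)}$ converges in $L^2$ and $R^{(l)}$ tends to zero in $L^1$, uniformly on $I$. The limit $V^*$ has all the required properties.\qed

\end{document}
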